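\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\kb}{{\bar k}}
\newcommand{\nd}{\mathrm{nd}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Pic}{Pic}
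\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\cores}{cor}

\title{Curve Classes on Rationally Connected Varieties over Non-Closed Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rational curves generate the Chow group of one-cycles of a smooth projective separably rationally connected variety over a finite field. Over an arbitrary field, every one-cycle becomes an integral combination of rational curves over the function field of a geometrically irreducible variety. This extension cannot be omitted over any infinite finitely generated field, over any non-archimedean local field, or over $\CC(t)$.
\end{abstract}

\maketitle

\section{Introduction}

Koll\'ar \cite{K10} and Voisin \cite{V} asked whether rational curves generate the second integral homology of a rationally connected complex variety. For the Chow group of one-cycles the question makes sense over every field $k$. Given a projective $k$-variety $X$, let $\Rat(X)\subset\CH_1(X)$ be the subgroup generated by the classes $f_*[\PP^1_L]$, where $L/k$ is finite and $f:\PP^1_L\to X$ is a $k$-morphism.

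\begin{question}\label{question}
Let $X$ be a smooth projective separably rationally connected variety over $k$. Is $\CH_1(X)=\Rat(X)$?
\end{question}

For $k=\CC$, Zong \cite{Z} proved this modulo algebraic equivalence. Tian and Zong then obtained the following result.

\begin{theorem}\label{TZ}
\cite[Theorem 1.3]{TZ} The answer is positive if $k$ is algebraically closed.
\end{theorem}

The homological question has since been answered by Hu and Wu \cite{HW} and by Tian and Xu \cite{TX}. Over $\mathbb{R}$, Wu \cite{Wu} shows by analytic methods that $\CH_1(X)$ is generated by curves with rational geometric components. Over a finite field the closest results are these:
\begin{itemize}
\item one-cycles modulo algebraic equivalence satisfy Galois descent, by Koll\'ar and Tian \cite{KT};
\item the integral $\ell$-adic cycle class map for one-cycles is onto for $\ell\ne\operatorname{char}k$, by Tian and Xu \cite[Theorem 1.3]{TX}.
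\end{itemize}
Both concern quotients of the Chow group. The passage from algebraic to rational equivalence in \cite{TZ} uses the divisibility of the group of points of a Jacobian, and this fails over a finite field.

Our main theorem holds over every field, and no prime is inverted in it.

\begin{theorem}\label{main}
Let $X$ be a smooth projective separably rationally connected variety over a field $k$, and let $\alpha\in\CH_1(X)$. There are a geometrically irreducible $k$-variety with function field $K$, morphisms $f_i:\PP^1_K\to X_K$ over $K$, and integers $n_i$ such that
$$\alpha_K=\sum_i n_i\,f_{i*}[\PP^1_K]\quad\text{in }\CH_1(X_K).$$
If $k$ is perfect and pseudo algebraically closed, one can take $K=k$.
\end{theorem}

Theorem \ref{TZ} gives such a relation over a finite extension of $k$. The point of Theorem \ref{main} is that $k$ is separably closed in $K$. This strengthens Theorem \ref{TZ} for complex varieties too: taking $k=\CC(S)$, a family of one-cycles over $S$ becomes a combination of families of rational curves after a dominant base change with \emph{irreducible} general fibers. Specialization gives the following.

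\begin{corollary}\label{finite}
Let $k$ be a perfect field over which every geometrically irreducible variety has a zero-cycle of degree one, for instance a finite field. Then $\CH_1(X)=\Rat(X)$ for every smooth projective separably rationally connected $k$-variety $X$.
\end{corollary}

One would like to remove the hypothesis on $k$. This is impossible, even if $X$ has a rational point, conics are allowed, and rational equivalence is weakened to numerical equivalence.

\begin{theorem}\label{counter}
Let $k$ be a field admitting a valuation whose value group is not divisible. There are a smooth projective separably rationally connected $k$-variety $X$ with $X(k)\neq\emptyset$, and a curve on $X$, which is not numerically equivalent to any $\ZZ$-linear combination of curves with rational geometric components.
\end{theorem}

This applies to every field with a discrete valuation. So Question \ref{question} has a negative answer over all non-archimedean local fields and over $\CC((t))$, and we obtain a complete answer for finitely generated fields.

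\begin{corollary}
Let $k$ be finitely generated over its prime field or over an algebraically closed field. Then Question \ref{question} has a positive answer for all $X$ if and only if $k$ is finite or algebraically closed.
\end{corollary}

Here is the plan of the proof of Theorem \ref{main}. We may assume that $k$ is perfect and pseudo algebraically closed. As in \cite{Z,TZ}, and following a suggestion of Koll\'ar recorded there, we attach rational curves to a curve $C$ and degenerate it over the moduli space of curves. Now, however, the class in $\CH_1(X)/\Rat(X)$ may change as the curve moves. We show that the change is governed by a finite abelian \'etale cover of the space of stable maps. So we need a Galois invariant family of curves with a chosen nonseparating node \emph{on this cover}. Since $\Mbar_{g,1}$ is simply connected, we can arrange that the fiber of the cover over a nodal curve is connected. This is not yet enough, because a stable map can have a whole chain of nodes over one node of its stabilization. The key step joins the different choices of a node, by sliding it along two copies of the same rational curve. Induction on the genus finishes the proof.

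Adding all Galois conjugates of a curve in order to get a geometrically irreducible family is a device of Koll\'ar \cite{K99}, developed in \cite{KSz,KT}. The abelian cover is modelled on unramified class field theory \cite{KaS}. Tian and Xu \cite{TX} also follow \'etale covers along degenerations, for curves of genus one and for a cohomological purpose. The preprints \cite{HW,TX,Wu} are not used in our proofs. Combining \cite[Theorem 1.3]{TX} with Corollary \ref{finite} answers the analogue of the question of Koll\'ar and Voisin over a finite field:

\begin{corollary}
Let $X$ be a smooth projective separably rationally connected variety of dimension $n$ over $\FF_q$, and let $\ell\nmid q$. Then $H^{2n-2}_{\text{\'et}}(X,\ZZ_\ell(n-1))$ is generated over $\ZZ_\ell$ by the classes of morphisms $\PP^1_{\FF_{q^e}}\to X$, $e\geq1$.
\end{corollary}

\section{Preliminaries}

\begin{definition}
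A morphism $f:\PP^1\to X$ to a smooth variety is \emph{very free} if $f^*T_X$ is ample. A smooth projective geometrically connected $k$-variety $X$ is \emph{separably rationally connected} if $X_\kb$ has a very free curve.
\end{definition}

In this case there is a very free curve through every geometric point \cite[IV.3.9]{K96}, and $X_\kb$ is simply connected by a theorem of Koll\'ar \cite[3.6]{De}. The stack $\Mbar_{g,1}$, $g\geq 1$, is also simply connected over $\kb$. In characteristic zero this holds because Dehn twists generate the mapping class group \cite{BP}. It follows in characteristic $p$ by specialization, since the stack is smooth and proper over $\ZZ$.

\begin{definition}
A field $k$ is \emph{pseudo algebraically closed}, or \emph{PAC}, if every geometrically integral $k$-variety has a $k$-point.
\end{definition}

The $k$-points are then dense. Algebraic extensions of PAC fields are PAC, their absolute Galois groups have cohomological dimension at most one, and every field has a regular extension which is PAC \cite[11.1.1, 11.2.5, 11.6.2, 13.4.6]{FJ}. Over a perfect PAC field, the class of any curve with rational geometric components lies in $\Rat(X)$.

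We use the stacks of pointed stable maps, which are proper once the degree is fixed \cite{BM,AO}. We denote a stable map $f:C\to X$ by its source.

\begin{definition}
A \emph{tail at $x$} is a one-pointed stable map of genus zero which sends its marked point to $x\in X$. If $C$ is a pointed stable map, $p\in C$, and $\tau$ is a tail at $f(p)$, we write $C\cup_p\tau$ for the stable map obtained by gluing $\tau$ at $p$. If $p$ is a node or a marked point, we first insert a contracted $\PP^1$ at $p$ and glue $\tau$ to it.
\end{definition}

This is the gluing morphism on the universal curve, so it can be performed in families, with $C$, $p$ and $\tau$ all varying.

\begin{definition}
A \emph{connected submersion} is a smooth surjective morphism with geometrically irreducible fibers. A \emph{mobile family} is a family of tails over a variety $W$ whose evaluation map $W\to X$ is a connected submersion. A tail over $\kb$ is \emph{mobile} if it belongs to a mobile family over $\kb$.
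\end{definition}

Throughout, a \emph{torsor} is a torsor under a finite \'etale commutative group over the ground field.

\begin{lemma}\label{submersion}
Let $Y\to S$ be a smooth morphism of schemes of finite type over a perfect field $k$.
\begin{enumerate}
\item Let $Y'\to Y$ be a morphism such that $Y'\to S$ is a composition of smooth surjections and proper surjections. Suppose that each geometric fiber of $Y'$ maps into a single component of the fiber of $Y$. Then the union of these components is open in $Y$, and is a connected submersion over $S$.
\item If $Y\to S$ is a connected submersion, then a torsor $P$ on $Y$ which is trivial on the fibers over all $\kb$-points descends to $S$. A torsor on $S$ is trivial if its pullback to $Y$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
For a smooth morphism with a section, the union of the components of the fibers which meet the section is open \cite[15.6.5]{EGA}. This gives (1), since openness can be checked after base change to $Y'$.

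For (2), we may assume after a smooth surjective base change that $P\to S$ has a section. The corresponding open subset of $P$ maps to $Y$ by an \'etale map which is bijective on $\kb$-points, hence an isomorphism. Thus $P$ is trivial locally on $S$, and its direct image is the required torsor. For the last assertion, note that a section of the pullback is constant on the fibers.
\end{proof}

The lemma extends at once to quotients of schemes by $\mathrm{GL}_n$, and these include the stacks to which we apply it.

\begin{definition}
Let $(C,c)$ be a connected nodal curve with a smooth marked point. A \emph{comb} with \emph{handle} $f:C\to X$ is a curve $C^*\subset X\times C$ which is geometrically the union of the graph of $f$ and of finitely many \emph{teeth}, possibly none. A tooth is a smooth rational curve in $X\times\{p\}$ through $f(p)$, and the points $p$ are distinct, smooth and different from $c$. The comb is \emph{good} if $H^1(C^*,\cN(-c))=0$, where $\cN$ is its normal bundle in $X\times C$.
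\end{definition}

Fix $g$. Let $\cE$ be the scheme of pointed connected nodal curves of genus $g$, embedded in some projective space with $H^1(C,\cO(1))=0$. It is smooth over the stack $\mathfrak M_{g,1}$ of prestable curves. Good combs form an open subset of the relative Hilbert scheme over $\cE$, because in a small deformation each tooth either persists or is smoothed into the handle. By the deformation theory of local complete intersections \cite[I.2]{K96}, this open subset is smooth over $\cE\times X$, the map to $X$ being evaluation at $c$.

\section{Proof of the Main Theorem}

Until the proof of Theorem \ref{main}, the field $k$ is perfect and PAC, and $X$ is smooth, projective and separably rationally connected of dimension at least $3$. Put $Q=\CH_1(X)/\Rat(X)$.

We begin by choosing the teeth. Families of very free curves whose \emph{generic} evaluation fiber is irreducible go back to Koll\'ar \cite{K03}; see also \cite[Proposition 3.2]{TX}. We need all fibers to be irreducible.

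\begin{lemma}\label{teeth}
There is an open subset $R\subset\Hom(\PP^1,X)$ of very free embeddings which, with marked point $0$, is a mobile family.
\end{lemma}

\begin{proof}
Let $\cF$ be the stack of tails on which $T_X$ is globally generated. It is smooth over $\mathfrak M_{0,1}\times X$. The \emph{sum} of several tails at $x$ is obtained by gluing them to a contracted $\PP^1$ with a new marked point. Its component in $\cF_x$ depends only on the components of the summands, and not on their order.

Choose a finite union $W$ of components of the very free locus of $\Hom(\PP^1,X)$ such that evaluation at $0$ is surjective. Take one curve $\sigma_i$ in each component of the geometric generic fiber of $W\to X$. The component of $\sum\sigma_i$ is Galois invariant. Hence the component $\cF_0$ of $\cF$ containing this sum has geometrically irreducible fibers over a dense open set $X^\circ\subset X$.

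Let $R_0\subset\cF_0$ be the open substack of irreducible very free curves. We claim that $R_0\to X$ is onto. Given $x$, there is a member $f$ of $W$, over a large algebraically closed field, with $f(0)=x$ and $f(\infty)$ generic. We can use $(f,\infty)$ as one of the $\sigma_i$. Move the marked point of the sum to the point $0$ of $f$, and smooth the nodes while keeping its image fixed. This gives a point of $R_0$ over $x$.

Next we show that all sums $\sigma+\rho$ with $\sigma,\rho\in R_{0,x}$ lie in one component of $\cF_x$. After a deformation fixing $x$, the curve $\sigma$ meets $X^\circ$. Then $\PP^1\times_{\sigma,X}R_0$ is smooth over $\PP^1$ with irreducible general fibers, so it is connected. It parametrizes the tails $\sigma\cup_p\rho$ at $x$, and for $p=0$ these are all the sums $\sigma+\rho$. So the component of $\sigma+\rho$ is independent of $\rho$, and by symmetry of $\sigma$.

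By Lemma \ref{submersion}(1), applied to $R_0\times_XR_0\to\cF$, these components form an open substack which is a connected submersion over $X$. On a general smoothing of $\sigma+\rho$ all summands of $T_X$ have degree at least $2$. So a general member of each fiber is an embedding \cite[II.3.14]{K96}. Let $R$ be the set of very free embeddings which belong to this substack.
\end{proof}

We treat two moduli stacks $\cM$ together, each with a map to a base $B$.
\begin{itemize}
\item[(I)] Fix $g\geq1$ and $x_0\in X(k)$. Then $\cM$ parametrizes one-pointed stable maps of genus $g$ which send the marked point to $x_0$, and $\cM\to B=\Mbar_{g,1}$ is stabilization.
\item[(II)] $\cM$ parametrizes tails, and $\cM\to B=X$ is evaluation.
\end{itemize}
In each case let $\cH$ be the scheme of those good combs over $\cE$ whose projection to $X$ is a member of $\cM$. It is smooth, with quasi-projective components, and we have a morphism $\cH\to\cM$.

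The composite $\cH\to B$ is flat with geometrically reduced fibers. In case (II) it is smooth. In case (I) it is a smooth map followed by $\mathfrak M_{g,1}\to\Mbar_{g,1}$. On smooth charts the latter is a forgetful map $\Mbar_{g,1+m}\to\Mbar_{g,1}$ \cite{Be}, which is a composition of nodal curves.

The next lemma is a version in families of the comb construction of \cite{GHS}.

\begin{lemma}\label{combs}
Let $S\to\cM$ be a morphism from a stack of finite type. There are a representable connected submersion $\widetilde S\to S$ and a morphism $\widetilde S\to\cH$ which sends a point over $s$ to a comb with handle $C_s$ and teeth in $R$. For a general point over $s$, the teeth are attached outside any given finite subset of $C_s$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be a high power of a relatively ample line bundle on the family of curves. Consider the following data over $s$: a basis of $H^0(C_s,\mathcal L)$, a reduced divisor $D\in|\mathcal L|_{C_s}|$ of smooth unmarked points, and a member of $R$ over $f(p)$ for each $p\in D$. The last datum is a point of a Weil restriction along $D$. By Lemma \ref{teeth} these data form a connected submersion over $S$. Let $\widetilde S$ be the open subset where the resulting comb is good. We must show that it meets every fiber.

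Write $C=C_s$. On the tooth $E_p$ attached at $p$, the bundle $\cN$ contains $\cN_{E_p/X}\oplus\cO$ with finite colength, so $H^1(E_p,\cN(-p))=0$. On $C$, it is the sheaf of sections of $f^*T_X$ with a simple pole allowed at each $p\in D$ in the tangent direction $v_p$ of $E_p$. Therefore $H^1(C^*,\cN(-c))$ is dual to
$$\{\omega\in H^0(C,f^*\Omega_X\otimes\omega_C(c)) : \omega(v_p)=0\text{ for all }p\in D\}.$$
Choose $h$ and $b$, independent of $s$, such that this $H^0$ has dimension at most $h$, and such that a section has at most $b$ zeros on any component where it does not vanish identically. We may assume that $D$ has more than $b+h$ points on each component.

The tangent vectors of the members of $R_x$ span $T_xX$, since $R$ is an open set of very free curves. So for any $\omega\neq0$ satisfying the conditions imposed so far, we can choose a tooth at an unused point of $D$ with $\omega(v_p)\ne0$. After at most $h$ steps the space above is zero.
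\end{proof}

\begin{proposition}\label{connected}
Let $C\in\cM(k)$. There are a normal geometrically irreducible stack $T$, a finite morphism $T\to\cM$ and a point $t\in T(k)$ such that:
\begin{enumerate}
\item $C_t$ is obtained from $C$ by successively attaching teeth in $R$, outside any given finite subset of $C$;
\item for every connected finite \'etale cover $T'\to T_\kb$, the geometric fibers of the proper map $T'\to B_\kb$ are nonempty and connected.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{combs} and the PAC property, $C$ is the handle of a good comb over $k$ with teeth in $R$. The component of $\cH$ containing it is geometrically irreducible and dominates $B$. Let $T_0\subset\cM$ be the closure of its image. Then $T_0\to B$ is proper and surjective.

The stack $\widetilde T_0$ is geometrically irreducible, so it maps to a geometrically irreducible component $\cH_1$ of $\cH$. Let $T$ be the normalization of the closure of the image of $\cH_1$ in $\cM$. We have morphisms $\widetilde T_0\to\cH_1\to T$ over $B$. A general $k$-point of $\widetilde T_0$ over the first comb gives $t$.

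To prove (2) we work over $\kb$. Let $T'\to B'\to B$ be the Stein factorization. Then $B'$ is normal, irreducible and finite over $B$. Primes on $\widetilde T_0$ and $\cH_1$ will denote the pullbacks of $T'$.

We claim that the image of $\widetilde T_0'\to T_0\times_BB'$ is closed. It is constructible, so it suffices to show that it is stable under specialization. Let $O$ be a valuation ring with algebraically closed fraction field $\Omega$. Take an $O$-point of $T_0\times_BB'$ whose generic point lifts to $y\in\widetilde T_0'(\Omega)$. Since $O$ is strictly henselian, the underlying $O$-point of $T_0$ lifts to an $O$-point $s$ of $\widetilde T_0$. The fiber of $\widetilde T_0$ over $\Spec\Omega$ is connected. So $s_\Omega$ lifts to the component of $y$ in the fiber of $\widetilde T_0'$, and this lift extends over $O$ by finiteness. The component of $y$ maps to a single point of the finite fiber of $T_0\times_BB'$. By separatedness we have therefore lifted the given $O$-point, which proves the claim.

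It follows that the image of $\widetilde T_0'$ in $B'$ is closed. It surjects onto $B$, so it is all of $B'$. Hence $\cH_1'\to B'$ is onto. The preimage of a point $b'\in B'(\kb)$ is a nonempty open subset of a fiber of $\cH_1'\to B$, so it contains a point where $\cH_1'\to B$ is smooth. Thus $B'\to B$ has an \'etale local section through $b'$. As $B'$ is normal and finite over $B$, it is \'etale at $b'$. Since $B$ is simply connected, $B'=B$.
\end{proof}

\begin{corollary}\label{mobile}
Let $A\to X$ be a map from a connected nodal curve of genus zero over $\kb$, and let $p,p'$ be smooth points of $A$. By successively attaching teeth in $R$ away from $p$ and $p'$, one can obtain a mobile tail $(A^+,p)$.
\end{corollary}

\begin{proof}
Attach a few teeth to make $(A,p)$ stable, and apply Proposition \ref{connected} in case (II) over $\kb$. The geometric fibers of $T\to X$ are connected, hence so are those of $\widetilde T\to X$. Now apply Lemma \ref{submersion}(1) to $\widetilde T\to\cH\to X$.
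\end{proof}

We turn to the variation of the class of a curve in $Q$. Let $M$ be a smooth quasi-projective geometrically irreducible variety, carrying a flat projective family of curves with a map to $X$. Pushing forward the fibers gives a homomorphism $q:Z_0(M)\to Q$. If $D$ is a smooth projective curve and a dense open subset of $D$ maps to $M$, then $q$ factors there through $\Pic(D)$, since the family defines a correspondence from $D$ to $X$.

\begin{lemma}\label{exponent}
The homomorphism $q$ is killed by an integer $N>0$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{TZ} to the geometric generic member of the family. The resulting relation spreads out over a smooth variety which is finite and flat, of some degree $N$, over a dense open set $M^\circ\subset M$. Specializing and pushing forward gives $Nq(m)=0$ for the closed points $m\in M^\circ$. Any other closed point is equivalent, on a suitable curve, to a zero-cycle supported in $M^\circ$.
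\end{proof}

\begin{proposition}\label{torsor}
Let $a\in M(k)$. There is a torsor $P\to M$ with $P_a(k)\neq\emptyset$ such that:
\begin{enumerate}
\item if $b\in M(k)$ and $P_b(k)\ne\emptyset$, then $q(b)=q(a)$;
\item if $L/k$ is finite, $Y$ is a smooth geometrically irreducible $L$-variety mapping to $M$, and $q$ takes the same value on the push-forwards of all $L$-points of $Y$, then $P$ is trivial on $Y\times_L\kb$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $M$ by $M\times\PP^2$, we may assume that $n=\dim M\geq2$. Let $M_1\supset M$ be the smooth locus of a normal projective compactification.

\emph{Step 1: an abelian cover.} Let $U$ be a dense open set of $(n-1)$-tuples of forms of large degree vanishing at $a$, which cut out smooth projective geometrically irreducible curves $D_u\subset M_1$. Let $\cD\to U$ be this family and $J$ its Jacobian. After shrinking $U$, multiplication by $N$ factors as a radicial isogeny $J\to J'$ followed by an \'etale isogeny $J'\to J$. Pull the latter back by $x\mapsto x-a$ to get an \'etale cover $\cD'\to\cD$. Each $D'_u\to D_u$ is geometrically a connected abelian cover. Since $k$ is perfect, a point $b\in D_u(k)$ which lifts to $D'_u(k)$ satisfies $b-a\in N\Pic(D_u)$. If $b\in M$, this gives $q(b)=q(a)$.

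Let $P$ be the normalization of $M_1$ in the separable closure of $k(M)$ in $k(\cD')$. Then $P$ is geometrically irreducible and has a $k$-point over $a$. The generic fiber of $\cD'\to P$ is geometrically irreducible. So by the PAC property there is a dense open set $M^\circ\subset M$ such that
\begin{equation}\tag{$*$}
b\in M^\circ(k)\ \text{ and }\ P_b(k)\neq\emptyset\quad\Longrightarrow\quad q(b)=q(a).
\end{equation}

Over $M_1\setminus\{a\}$, the variety $\cD$ is an open subset of a vector bundle. Its image meets every divisor, since a general $D_u$ does so outside $a$. Over $M_1\setminus\{a\}$ the product $P\times_{M_1}\cD$ is therefore normal and irreducible. It lies between $\cD'$ and $\cD$, so it is \'etale over $\cD$. Hence $P\to M_1$ is \'etale in codimension one, and everywhere by purity.

By Bertini's theorem the Galois closure of $P_\kb$ remains connected over a general $D_u$. There $P$ is a quotient of $D'_u$. So $P_\kb$ is an abelian Galois cover, and $P$ is a torsor under a finite Galois module $H$.

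\emph{Step 2: the cover determines $q$.} Define $\cl:Z_0(M_1)\to H^1(k,H)$ by $\cl(m)=\cores_{k(m)/k}[P_m]$. On a smooth projective curve in $M_1$ it factors through the Picard group, because the induced torsor on a symmetric power is constant along linear systems. Its restriction to the group $Z_0(M)^0$ of cycles of degree zero is onto. Indeed $\cl(a)=0$, and every twist of $P$ has a $k$-point over $M$.

Let $z\in Z_0(M)^0$ with $\cl(z)=0$. Choose a smooth projective geometrically irreducible curve $D\subset M_1$ which contains $a$ and the support of $z$ and meets $M^\circ$ \cite{AK}. Put $N'=N|H|$. The curve
$$\{(b,y)\in D\times\operatorname{Jac}(D): b-a-z=N'y\}$$
is geometrically irreducible, so it has a $k$-point with $b\in M^\circ$. Then $\cl(b)=0$, and $q(z)=q(b)-q(a)=0$ by $(*)$. Thus $q=\gamma\circ\cl$ on $Z_0(M)^0$, for a homomorphism $\gamma:H^1(k,H)\to Q$.

\emph{Step 3: the smallest cover.} Call a submodule $H'\subset H$ \emph{negligible} if $\gamma$ kills the image of $H^1(k,H')$. The functor $H^1(k,-)$ preserves surjections of finite modules, since $k$ has cohomological dimension at most one. So a sum of negligible submodules is negligible, and there is a largest one, $H_0$. We show that $P/H_0$ has the required properties. Property (1) follows from Step 2 and the exact sequence of cohomology.

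For (2), choose $y_0\in Y(L)$, and let $H_Y\subset H$ be the monodromy group of $P$ on $Y\times_L\kb$. The difference of $P|_Y$ and the constant torsor $P_{y_0}$ reduces to a geometrically connected $H_Y$-torsor. All its twists have $L$-points. Hence every element of the image of $H^1(L,H_Y)$ in $H^1(L,H)$ has the form $[P_y]-[P_{y_0}]$ with $y\in Y(L)$, and is killed by $\gamma\circ\cores_{L/k}$. By Shapiro's lemma and the preservation of surjections, the submodule generated by the conjugates of $H_Y$ is negligible. So $H_Y\subset H_0$.
\end{proof}

We now compare the nodes of a stable map. Let $\cM$ be as in case (I). Let $\cM^{\nd}$ be the stack of its members with a chosen nonseparating node; it is finite over $\cM$. For a torsor $P$ on a component of $\cM$, put $P^{\nd}=P\times_\cM\cM^{\nd}$. In the following definition and three lemmas we work over $\kb$, and all chosen nodes are nonseparating.

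\begin{definition}
A torsor on a connected component of $\cM$ is \emph{admissible} if it is trivial on every smooth connected family obtained from one fixed stable map by attaching a variable tail at a variable point. Two nodes $n,n'$ of $C$ are \emph{linked} if, for every admissible torsor $P$ on the component of $C$ and every $\xi\in P_C$, the points $(C,n,\xi)$ and $(C,n',\xi)$ lie in the same connected component of $P^{\nd}$.
\end{definition}

Linking is an equivalence relation. In a connected family of triples $(C,n,n')$ it holds for all members if it holds for one.

Let $\cM^\circ$ be the union of the connected components of $\cM$ which contain a map whose dual graph is a tree. Attaching a mobile tail to a member of $\cM^\circ$ gives a member of $\cM^\circ$. Indeed, if $\cC$ is the universal curve over a connected component and $W$ is a mobile family, then $\cC\times_XW$ is connected.

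\begin{lemma}\label{cross}
Let $C\in\cM^\circ$, let $n$ be a node of $C$, and let $\tau$ be a mobile tail at $f(n)$. Then the two nodes of $C\cup_n\tau$ over $n$ are linked.
\end{lemma}

\begin{proof}
Let $W$ be a mobile family containing $\tau$, and let $\cC$ be the universal curve over the component of $C$. Pull back an admissible torsor $P$ by the gluing map $\cC\times_XW\to\cM$. By Lemma \ref{submersion}(2) it descends to $\cC$.

Consider a fiber of $\cC$ whose dual graph is a tree. The torsor is trivial on each of its components $C_j$, by admissibility for the family $C_j\times_XW$. So it is trivial on this fiber. For a proper flat family with reduced fibers, the number of geometric connected components is locally constant. Applying this to the total space of the torsor, we see that the torsor is trivial on every fiber of $\cC$. In particular $P$ is trivial on $C\times_XW$.

The normalization $\widehat C$ of $C$ at $n$ is connected, hence so is $\widehat C\times_XW$. Choosing the node $n$ gives a morphism $\widehat C\times_XW\to\cM^{\nd}$. It sends the two points over $(n,\tau)$ to $C\cup_n\tau$ with the two nodes in question. A section of $P$ on $C\times_XW$ through $\xi$ lifts this morphism to $P^{\nd}$, with the same value $\xi$ at both points.
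\end{proof}

\begin{lemma}\label{move}
Let $n,n'$ be nodes of $C\in\cM^\circ$, and let $W$ be a mobile family. If the nodes over $n$ and $n'$ are linked in $C\cup_p\tau$ for one $(p,\tau)\in C\times_XW$, then they are linked for all $(p,\tau)$.
\end{lemma}

\begin{proof}
When $p$ is $n$ or $n'$, the choice of a node over it does not matter, by Lemma \ref{cross}. For each component $C_j$ of the normalization of $C$, we have a connected family of triples over $C_j\times_XW$. The images of these families cover the connected scheme $C\times_XW$.
\end{proof}

Let $\theta$ be a nonempty finite list of mobile tails at $x_0$, attached at distinct points of $\PP^1\setminus\{0,\infty\}$, where $\PP^1$ is contracted to $x_0$. We write $C+\theta$ for the result of gluing $0$ to the marked point of $C$ and marking $\infty$.

\begin{lemma}\label{slide}
Let $C=C_1\cup A\in\cM^\circ$, where $C_1$ is connected and contains the marked point, and $A$ is connected of genus zero. Suppose that $A$ meets $C_1$ in exactly two nodes $n,n'$, which lie on the same component $A_0$ of $A$. Then there is a finite list of mobile tails at $x_0$ such that $n$ and $n'$ are linked in $C+\theta$ whenever $\theta$ contains this list.
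\end{lemma}

\begin{proof}
Let $p,p'\in A_0$ be the points at $n,n'$. Corollary \ref{mobile} gives mobile tails $(A^+,p)$ and $(A',p')$, each obtained from $A$ by attaching teeth in $R$ away from $p$ and $p'$. The list consists of one member of $R_{x_0}$ for each tooth of $A^+$, and one tail at $x_0$ from a mobile family containing $(A',p')$.

Using Lemma \ref{move}, move these tails one at a time. First turn $A$ into $A^+$, and then attach $A'$ at $n'$. The lemma applies because, at every step, the curve without the moving tail is obtained from $C$ by attaching mobile tails. Let $C_2$ be $C_1$ with the unused tails of $\theta$. It is enough to link $n$ to a node over $n'$ in $(C_2\cup A^+)\cup_{n'}A'$.

Both $A^+$ and $A'$ contain a copy of $A_0$, with the same map to $X$. For $a\in A_0$, add $a$ as a second marked point to $(A^+,p)$ and to $(A',p')$, inserting a contracted $\PP^1$ when $a$ is a special point. Glue the two new marked points to form a node $m$. Then glue $p\in A^+$ and $p'\in A'$ to $C_2$ to form nodes $n$ and $n'$. We get a family of stable maps over $A_0$ with three chosen nodes $n,m,n'$.
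\begin{itemize}
\item For $a=p'$ the curve is $(C_2\cup A^+)\cup_{n'}A'$, and $m$ is a node over $n'$.
\item For $a=p$ the curve is $(C_2\cup A')\cup_{n}A^+$, and $n,m$ are the two nodes over $n$.
\end{itemize}
By Lemma \ref{cross}, $n$ and $m$ are linked for $a=p$. So they are linked for $a=p'$.
\end{proof}

We return to the perfect PAC field $k$.

\begin{proposition}\label{PAC}
We have $\CH_1(X)=\Rat(X)$.
\end{proposition}

\begin{proof}
Finite extensions of $k$ are perfect and PAC, and push-forward preserves $\Rat$. So it suffices to show, for all such fields at once, that $f_*[C]\in\Rat(X)$ for every map $f:C\to X$ from a smooth projective geometrically connected curve. We use induction on its genus $g$, the case $g=0$ being clear. For $g\geq 1$, mark a $k$-point of $C$ and let $x_0$ be its image. Take $T$ and $t$ from Proposition \ref{connected} in case (I).

Let $E\in\Mbar_{g,1}(k)$ be an irreducible curve with a $k$-rational node $\nu$. Let $\Gamma$ be the fiber of $T$ over $E$. Let $\Gamma_1\to\Gamma$ be the finite surjection parametrizing the nonseparating nodes over $\nu$. On each member of $\Gamma$ these nodes form a chain, and two consecutive ones are as in Lemma \ref{slide}. Note that $T_\kb$ maps to $\cM^\circ$, since it is connected and has members over smooth curves.

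Choose a point on each of the finitely many connected components of $(\Gamma_1\times_\Gamma\Gamma_1)_\kb$. Apply Lemma \ref{slide} to all consecutive pairs of nodes over $\nu$ on the corresponding curves. Let $\theta$ be a nonempty list containing all the resulting lists and their Galois conjugates. Attach its members at conjugate points of $\PP^1$, so that adding $\theta$ is a morphism $j:T\to\cM$ over $k$. Then
\begin{equation}\tag{$**$}
\text{for every $s\in\Gamma(\kb)$, all nodes over $\nu$ are linked in $C_s+\theta$.}
\end{equation}

Let $\cM_0$ be the connected component of $\cM$ containing $j(T)$. It has a $k$-point, so it is geometrically connected. The stack $\widetilde\cM_0$ of Lemma \ref{combs} maps to a geometrically irreducible component $M$ of $\cH$. Choose a $k$-point of $\widetilde\cM_0$ over $j(t)$, with image $a\in M(k)$. We have only added rational curves, so $q(a)$ is the class of $f_*[C]$ in $Q$.

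Let $P_M$ be the torsor which Proposition \ref{torsor} gives for $(M,a)$. Varying the teeth does not change the class in $Q$. By Proposition \ref{torsor}(2), the pullback of $P_M$ is therefore trivial on the fibers of $\widetilde\cM_0\to\cM_0$ over $\kb$-points. So it descends to a torsor $P$ on $\cM_0$, with a $k$-point over $j(t)$. Moreover $P_\kb$ is admissible. Indeed, a family $Y$ as in the definition of admissibility is defined over a finite extension of $k$, and Proposition \ref{torsor}(2) applies to $Y\times_{\cM_0}\widetilde\cM_0$.

Let $T'$ be a connected component of $j^*P$ with a $k$-point. It is geometrically connected. By Proposition \ref{connected}(2), its fiber $\Gamma'$ over $E$ is nonempty and geometrically connected. Put $\Gamma_1'=\Gamma'\times_\Gamma\Gamma_1$, and consider the $k$-morphism $\Gamma_1'\to P^{\nd}$. It gives a locally constant function from $\Gamma'_{1,\kb}$ to $\pi_0(P^{\nd}_\kb)$. By $(**)$, this function is constant on the fibers of the finite surjection onto $\Gamma'_\kb$. Hence it is constant, and its value is Galois invariant. Thus $P^{\nd}$ has a geometrically connected component over $k$.

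Let $M^{\nd}$ parametrize the members of $M$ with a chosen nonseparating node on the handle. It is smooth, because $M\to\mathfrak M_{g,1}$ is smooth. The pullback to $\widetilde\cM_0$ of the component just found is geometrically connected, and it maps to the smooth scheme $P_M\times_MM^{\nd}$. This scheme therefore has a geometrically irreducible component, and so a $k$-point. Let $b\in M(k)$ be its image.

We have $q(b)=q(a)$ by Proposition \ref{torsor}(1). The curve $C_b$ has arithmetic genus $g$ and a nonseparating node, so all its geometric components have geometric genus less than $g$. By induction $q(b)=0$.
\end{proof}

\begin{lemma}\label{ground}
The group $\Rat(X)$ is generated by the $k$-morphisms $\PP^1_k\to X$.
\end{lemma}

\begin{proof}
Let $D$ be a smooth projective geometrically connected curve. For a complete linear system of large degree on $D$, the monodromy on the points of a general divisor is the full symmetric group: it is doubly transitive, and a divisor with exactly one double point gives a transposition. So the ordered reduced divisors in the system form a geometrically irreducible variety. It follows that $\Pic(D)$ is generated by the $k$-points of any dense open subset of $D$. Now consider a family of curves over a smooth quasi-projective geometrically irreducible base. Cutting the base down to a curve, we see that the class of each closed fiber is an integral combination of the fibers over $k$-points of any dense open set.

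Let $F$ be the subgroup generated by $k$-morphisms from $\PP^1_k$. By the above it contains the classes of all closed points of $R$. A tail over $k$ is the handle of a good comb over $k$ with teeth in $R$. On a dense open subset of the component of $\cH$ containing this comb, the handle is smooth and the teeth lie in $R$. The $k$-points of this subset have classes in $F$. Hence so does the comb, and so does the tail.

Finally take $f:\PP^1_L\to X$ and $x_0\in X(k)$. Any two $L$-points of $X$ lie on a smooth rational curve over $L$ \cite[Theorem 19]{KSz}. Joining $x_0$ to $f(0)$, we write the class of $f$ as a difference of the classes of two tails at $x_0$ over $L$. The sum of the conjugates of such a tail is a tail over $k$, so its class is in $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $X$ by $X\times\PP^3$ and projecting back, we may assume $\dim X\geq3$. If $k$ is perfect and PAC, the result follows from Proposition \ref{PAC} and Lemma \ref{ground}.

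In general let $\Omega$ be the perfect closure of a regular PAC extension of $k$. The required relation holds over $\Omega$, hence over a subfield $K$ which is finitely generated over $k$. Since $k$ is separably closed in $\Omega$, the field $K$ is the function field of a geometrically irreducible $k$-variety.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Spread out the relation of Theorem \ref{main} over a smooth geometrically irreducible variety $V$. Specializing at a closed point $v$ and pushing forward gives $[k(v):k]\,\alpha\in\Rat(X)$. By hypothesis these degrees have greatest common divisor one. Finite fields satisfy the hypothesis by the Lang--Weil estimates.
\end{proof}

\section{Counterexamples over Valued Fields}

The equation below is modelled on the classical anisotropic form $\sum_{j=0}^{d-1}t^jx_j^d$. We replace $x_j^d$ by a binary form over $k(u)$ whose zeros are defined over curves of positive genus.

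\begin{proof}[Proof of Theorem \ref{counter}]
Let $v$ be the valuation, with ring $O$, residue field $\kappa$ and value group $\Lambda$. Choose a prime $\ell$ and $t\in O$ with $v(t)\notin\ell\Lambda$. Let $d\geq5$ be a power of $\ell$. Write $d=d_1+d_2$, where $d_1\in\{2,3\}$ is prime to $\ell$.

\emph{Construction.} Fix an elliptic curve $E_0$ over the prime field $\kappa_0$ of $\kappa$. For $i=1,2$, choose a function of degree $d_i$ on $E_0$, and a generator of $\kappa_0(E_0)$ over the rational subfield it defines. These map $E_0$ birationally onto a curve $\bar g_i(u;x,y)=0$ of some bidegree $(m_i,d_i)$ in $\PP^1_u\times\PP^1_{x,y}$.

Lift $\bar g_i$ to a form $g_i$ over $O$. We require $g_1$ to vanish at a fixed $O$-point lifting the image of the origin of $E_0$. Such lifts are Zariski dense among the forms vanishing at that point. So we may assume that the curve $g_1=0$ is smooth over $k$ and generically \'etale over $\PP^1_u$.

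Use coordinates $x_j,y_j$, $0\leq j<d$, on $\PP^{2d-1}$. Let $E\subset\PP^1_u\times\PP^{2d-1}$ be the smooth curve with ideal
$$I=\big(g_1(u;x_0,y_0),\ x_1,y_1,\dots,x_{d-1},y_{d-1}\big).$$
It has a $k$-point, and its degree over $\PP^1_u$ is $d_1$. Define $X\supset E$ by
\begin{equation}\tag{$\dagger$}
\sum_{j=0}^{d-1}t^j\,g_1(u;x_j,y_j)\,g_2(u;x_j,y_j)+t^dG=0,
\end{equation}
where $G\in I$ has bidegree $(m_1+m_2,d)$ and coefficients in $O$. These equations are Zariski dense among all forms of that bidegree in $I$, so we may take $X$ general in this linear system.

Then $X$ is smooth. Indeed, the system is very ample outside $E$, and it generates the twisted conormal bundle of $E$, whose rank exceeds $\dim E$.

A general fiber of $X\to\PP^1_u$ is a general hypersurface of degree $d$ through $d_1\leq3$ distinct collinear points. All such configurations are projectively equivalent over $\kb$. So this fiber is a general Fano hypersurface, and it is separably rationally connected \cite{CZ}. By \cite{GHS,dJS}, $X_\kb\to\PP^1_u$ has a section. Attaching very free curves in the fibers and smoothing gives a section with ample normal bundle. Hence $X$ is separably rationally connected.

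\emph{Degrees of rational curves.} Let $C\subset X$ be an integral curve with rational geometric components. We show that its degree over $\PP^1_u$ is divisible by $\ell$. Since $\ell\nmid d_1$, this proves the theorem for the curve $E$.

Suppose that $[k(C):k(u)]$ is finite and prime to $\ell$. Give $k(u)$ the Gauss valuation, with value group $\Lambda$ and residue field $\kappa(u)$. The degree is the sum of the henselian local degrees, and each of these is a multiple of the ramification index. So there is an extension $w$ to $k(C)$ whose value group $\Lambda_w$ contains $\Lambda$ with index prime to $\ell$. Then $v(t)$ has order $d$ in $\Lambda_w/d\Lambda_w$.

The field $k(C)$ embeds in a rational function field in one variable over $\kb$. Extend $w$ to that field. Its residue field contains the transcendental element $u$, so it is a rational function field over $\bar\kappa$, by the ruled residue theorem \cite{O}. There is no nonconstant map $\PP^1\to E_0$. Hence the binary form $\bar g_1\bar g_2$ has no nontrivial zero over the residue field of $w$.

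Evaluate $(\dagger)$ at the generic point of $C$. Put $\mu_j=\min(w(x_j),w(y_j))$, and scale the coordinates so that $\min_j\mu_j=0$. By what we have just shown, the $j$-th term has value $jv(t)+d\mu_j$ whenever $(x_j,y_j)\neq(0,0)$. These values are distinct modulo $d\Lambda_w$. The least of them is at most $(d-1)v(t)$, whereas $w(t^dG)\geq dv(t)$. So exactly one term of $(\dagger)$ has least value, which is a contradiction.
\end{proof}

\begin{remark}
Our results do not decide Question \ref{question} for every field. They leave open the fields which have only divisible value groups and do not satisfy the hypothesis of Corollary \ref{finite}. For an imperfect PAC field of characteristic $p$, applying the corollary to the perfect closure shows only that $\CH_1(X)/\Rat(X)$ is $p$-primary torsion.
\end{remark}

\end{document}
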